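\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Frob}{\mathrm{Frob}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

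\numberwithin{equation}{subsection}

\title{Non-solvable quintic fields ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Jones and Roberts predicts that every nontrivial finite group with cyclic abelianization is the Galois group of infinitely many extensions of $\Q$, each ramified at only one prime number. We prove this prediction for the non-solvable group $S_5$: for $\gg X^{3/4}/\log X$ primes $p\leq X$ there is a quintic field of discriminant $-p^3$ whose Galois closure has group $S_5$. It follows that infinitely many cyclotomic fields $\Q(\zeta_p)$ have a non-solvable unramified extension, and that non-liftable mod $5$ modular forms of weight one exist at infinitely many prime levels.
\end{abstract}

Let $G$ be a nontrivial finite group and $p$ a prime number. As in \cite{JR}, a \emph{$G$-$p$ field} is a Galois extension of $\Q$ with group $G$ in which no prime number other than $p$ ramifies. For odd $p$, class field theory shows that such a field can exist only if $G^{\ab}$ is cyclic. Jones and Roberts \cite{JR} conjecture that when $G^{\ab}$ is cyclic, the number of $G$-$p$ fields with $p\leq X$ is asymptotic to a positive multiple of the number of primes up to $X$. In particular there should be a $G$-$p$ field for infinitely many $p$. The existence of just one is already an instance of the minimal ramification conjecture of Boston and Markin \cite{BM}.

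If the group is allowed to change with $p$, non-solvable examples come from automorphic forms. Elliptic modular forms of level one give a non-solvable field ramified only at $p$ for each $p\geq 11$ (see \cite{Ser73}), and the four remaining primes were treated in \cite{Dem}, \cite{DGV} and \cite{Die}. The groups that arise are linear groups in characteristic $p$, so these constructions say nothing about a fixed $G$ as $p$ grows.

For a fixed non-solvable group one has the tables of \cite{JR}, results over function fields (\cite{BEF}, \cite{Shu}), and results obtained by specializing covers of the projective line. Plans observed that Schinzel's Hypothesis H yields realizations of $S_n$ with one ramified prime (Remark 3.10 of \cite{Pla}). Bary-Soroker and Schlank \cite{BSS} replaced this hypothesis by the Green-Tao-Ziegler theorem, at the cost of allowing three ramified prime numbers. As far as we know, no non-solvable group $G$ has been shown unconditionally to admit a $G$-$p$ field for infinitely many $p$.

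We show that $S_5$ is such a group (Theorem \ref{thm:main}). The fields are explicit. Suppose that $a$ and $b$ are integers, that $3\nmid b$, and that
\begin{equation}\label{eq:intro prime}
p=64a^2+20ab^2+5275b^4
\end{equation}
is prime. We prove that the splitting field of
\begin{equation}\label{eq:intro poly}
b^2(z^5-5z^4+5z^2-320z+1024)-4az^2(z-4)
\end{equation}
is then an $S_5$-$p$ field, and that this accounts for $\gg X^{3/4}/\log X$ primes $p\leq X$. This establishes the infinitude predicted by Jones and Roberts for $S_5$, though not their asymptotic formula. For the same primes we obtain an everywhere unramified $\SL_2(\F_5)$-extension of $\Q(\zeta_p)$ (Theorem \ref{thm:cyclotomic}), and a mod $5$ eigenform of weight one and level $p$ that does not come from characteristic $0$ (Theorem \ref{thm:weight one}).

The proof has an analytic and an algebraic ingredient. The first is the theorem of Friedlander and Iwaniec \cite{FI} on primes of the form $x^2+y^4$, as extended by Xiao \cite{Xia} to polynomials $f(x,y^2)$ with $f$ a binary quadratic form. It suits covers of $\PP^1$ that are branched over a pair of conjugate quadratic points, and over $\infty$ with index $2$. At a parameter $x/y^2$ the conjugate points contribute the single prime $f(x,y^2)$, while $\infty$ contributes nothing because the denominator is a square. This reasoning gives no control over the primes of bad reduction of the cover, any one of which might ramify in every specialization. The second ingredient is an $S_5$-cover of this shape, branched over two points of $\Q(\sqrt{-15})$, for which $2$, $3$ and $5$ can all be kept unramified.

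Section \ref{sec:pencil} introduces the cover and computes its discriminant. Section \ref{sec:local} determines the splitting field of (\ref{eq:intro poly}) locally. Section \ref{sec:global} contains the main theorem and its applications.

\subsection{Acknowledgements}

Although our local computations are self-contained, they are guided by Beckmann's description \cite{Bec} of inertia in specializations of covers. The removal of ramification by means of perfect powers is familiar from Darmon and Granville \cite{DG}, and the strategy of combining specialization with prime values of polynomials is that of \cite{Pla} and \cite{BSS}. Our cover is a quadratic base change of a three-point cover with indices $(2,4,6)$. A cover with these indices and group $\PGL_2(\F_5)\cong S_5$ appears in Elkies' work \cite{Elk} on the Shimura curve of discriminant $6$.

\subsection{Notation and conventions}

The word \emph{prime} means prime number. For a prime $\ell$ we write $v_\ell$ for the valuation with $v_\ell(\ell)=1$ and $\Q_\ell^{\ur}$ for the maximal unramified extension of $\Q_\ell$. Inside the absolute Galois group $G_\Q$ we fix a decomposition group $G_\ell$, with inertia subgroup $I_\ell$ and a Frobenius element $\Frob_\ell$. Galois representations are continuous, and $\Fbar_5$ has the discrete topology.

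The discriminant of a polynomial $F=c\prod_{i=1}^n(z-z_i)$ is $\disc(F)=c^{2n-2}\prod_{i<j}(z_i-z_j)^2$. For a monic quintic this equals $\prod_i F'(z_i)$. We regard the Galois group of a separable quintic as a subgroup of $S_5$ through its action on the roots.

\section{A pencil of quintics}\label{sec:pencil}

In this section we study the polynomials $A-\lambda B$, where
\begin{equation*}
A=z^5-5z^4+5z^2-320z+1024,\qquad B=z^2(z-4).
\end{equation*}
Since $A(0)=2^{10}$ and $A(4)=-2^43^3$, the polynomials $A$ and $B$ have no common root.

\subsection{The degenerate members}\label{subsec:degenerate}

Let $r$ be a root of $z^2-7z+16$, so that $\Q(r)=\Q(\sqrt{-15})$. We denote conjugation in this field by a bar and the norm to $\Q$ by $\Nm$. Put
\begin{equation*}
s=\frac{5-3r}{2},\qquad \tau=\frac{75r-265}{4}.
\end{equation*}
From $r+\bar r=7$ and $r\bar r=16$ we get
\begin{equation}\label{eq:minimal polys}
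\begin{aligned}
2(z-s)(z-\bar s)&=2z^2+11z+32,\\
4(z-\tau)(z-\bar\tau)&=4z^2+5z+5275.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:identities}
The following identities hold:
\begin{enumerate}
\item $A-\tau B=(z-r)^3(z-s)^2$,
\item $A'B-AB'=z(z^2-7z+16)^2(2z^2+11z+32)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $r^2=7r-16$, $r^3=33r-112$ and $4s^2=33r-119$. The elementary symmetric functions of $r,r,r,s,s$ are therefore
\begin{align*}
3r+2s&=5,\\
3r^2+6rs+s^2&=(265-75r)/4=-\tau,\\
r^3+6r^2s+3rs^2&=260-75r=-(5+4\tau),\\
2r^3s+3r^2s^2&=-320,\\
r^3s^2&=-1024.
\end{align*}
As $A-\tau B=z^5-5z^4-\tau z^3+(5+4\tau)z^2-320z+1024$, this gives the first identity. Both sides of the second expand to
\begin{equation*}
z(2z^6-17z^5+40z^4-5z^3+640z^2-4352z+8192).\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:norms}
We have $\Nm(B(r))=2^{10}$, $\Nm(B(s))=2^93^3$ and $\Nm(r-s)=125/2$. In particular $B(r)$, $B(s)$ and $r-s$ are units in $\Z[1/30,r]$.
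\end{lemma}

\begin{proof}
Evaluating the minimal polynomials of $r$ and $s$ gives $\Nm(r)=\Nm(s)=16$, $\Nm(r-4)=4$, $\Nm(s-4)=54$ and $\Nm(r-1)=10$. The three norms follow, since $r-s=5(r-1)/2$. The ring $\Z[1/30,r]$ is stable under conjugation, so its elements of unit norm are units.
\end{proof}

\begin{remark}
By Lemma \ref{lem:identities}, the map $A/B:\PP^1\rightarrow\PP^1$ has exactly three branch points. Its ramification indices are $(3,2)$ over $\tau$ and over $\bar\tau$, and $(2,2,1)$ over $\infty$.
\end{remark}

\subsection{The discriminant}\label{subsec:discriminant}

\begin{proposition}\label{prop:disc}
For every $\lambda\in\Q$,
\begin{equation*}
\disc(A-\lambda B)=-2^{14}(4\lambda^2+5\lambda+5275)^3.
\end{equation*}
\end{proposition}

\begin{proof}
Write $F=A-\lambda B=\prod_{i=1}^5(z-z_i)$ and $\nu=\Nm(\lambda-\tau)$. No $z_i$ is a root of $B$. Because $A'B-AB'=F'B-FB'$, the second identity of Lemma \ref{lem:identities} shows that
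\begin{equation}\label{eq:derivative}
F'(z_i)=\frac{2(z_i-r)^2(z_i-\bar r)^2(z_i-s)(z_i-\bar s)}{z_i(z_i-4)}.
\end{equation}
We take the product over $i$, using $\prod_i(z_i-c)=-F(c)$. For the denominator,
\begin{equation*}
\prod_i z_i(z_i-4)=F(0)F(4)=A(0)A(4)=-2^{14}3^3.
\end{equation*}
The first identity of Lemma \ref{lem:identities} gives $F(r)=(\tau-\lambda)B(r)$ and $F(s)=(\tau-\lambda)B(s)$. Hence Lemma \ref{lem:norms} yields
\begin{equation*}
\prod_i(z_i-r)(z_i-\bar r)=2^{10}\nu,\qquad \prod_i(z_i-s)(z_i-\bar s)=2^93^3\nu.
\end{equation*}
Altogether
\begin{equation*}
\disc(F)=\frac{2^5\cdot(2^{10}\nu)^2\cdot 2^93^3\nu}{-2^{14}3^3}=-2^{14}(4\nu)^3,
\end{equation*}
and $4\nu=4\lambda^2+5\lambda+5275$ by (\ref{eq:minimal polys}).
\end{proof}

\section{Local behaviour of the specializations}\label{sec:local}

We now take $\lambda=4a/b^2$. Section \ref{subsec:admissible} fixes the conditions on $a$ and $b$, and Sections \ref{subsec:away from p} and \ref{subsec:at p} describe the decomposition groups of the resulting field.

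\subsection{Admissible pairs}\label{subsec:admissible}

Let $Q(x,y)=64x^2+20xy+5275y^2$. By completing the square, and by (\ref{eq:minimal polys}),
\begin{align}
16Q(x,y)&=(32x+5y)^2+15(75y)^2,\label{eq:square}\\
Q(x,y)&=4(\tau y-4x)(\bar\tau y-4x).\label{eq:factor}
\end{align}

\begin{definition}\label{def:admissible}
A pair $(a,b)\in\Z^2$ is \emph{admissible} if $3\nmid b$ and $Q(a,b^2)$ is prime.
\end{definition}

For the rest of Section \ref{sec:local} we fix an admissible pair and set $p=Q(a,b^2)$. Let $L=L_{a,b}$ be the splitting field over $\Q$ of
\begin{equation}\label{eq:P}
\begin{aligned}
P=P_{a,b}&=b^2A-4aB\\
&=b^2z^5-5b^2z^4-4az^3+(5b^2+16a)z^2-320b^2z+1024b^2.
\end{aligned}
\end{equation}
Multiplying a quintic by $b^2$ multiplies its discriminant by $b^{16}$, so Proposition \ref{prop:disc} gives
\begin{equation}\label{eq:disc P}
\disc(P)=-2^{14}b^4p^3.
\end{equation}

\begin{lemma}\label{lem:congruences}
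The integer $b$ is odd and prime to $a$, and $a\not\equiv2\pmod 3$. The prime $p$ does not divide $30b$, it splits in $\Q(r)$, and $p\equiv7\pmod{12}$.
\end{lemma}

\begin{proof}
If $b$ were even then $4$ would divide $p$, and the square of any common prime factor of $a$ and $b$ would divide $p$. Since $b\neq0$, equation (\ref{eq:square}) gives $p>5000b^4$, so $p\nmid 30b$. The same equation then shows that $-15$ is a nonzero square modulo $p$. Finally, $p\equiv 3b^4\equiv3\pmod4$ and $p\equiv(a+b^2)^2\equiv(a+1)^2\pmod3$. As $p\neq3$, it follows that $a\not\equiv2\pmod 3$ and $p\equiv1\pmod3$.
\end{proof}

\subsection{Primes other than $p$}\label{subsec:away from p}

\begin{proposition}\label{prop:unramified}
The field $L$ is unramified at every prime $\ell\neq p$. If $\ell\mid b$, then $P$ splits completely over $\Q_\ell(\sqrt a,\sqrt{-a})$.
\end{proposition}

\begin{proof}
If $\ell\nmid 2bp$, then the leading coefficient and the discriminant of $P$ are $\ell$-adic units, so $\ell$ is unramified.

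Suppose that $\ell\mid b$, and put $e=v_\ell(b)>0$. By Lemma \ref{lem:congruences} we have $\ell\nmid 2a$, so $E=\Q_\ell(\sqrt a,\sqrt{-a})$ is unramified over $\Q_\ell$. From (\ref{eq:P}) we see that $b^{-2}P(bz)$ and $b^3P(z/b)$ have integer coefficients, and that modulo $\ell$
\begin{align*}
P(z)&\equiv-4az^2(z-4),\\
b^{-2}P(bz)&\equiv16(az^2+64),\\
b^3P(z/b)&\equiv z^3(z^2-4a).
\end{align*}
In the residue field of $E$ these three polynomials have the simple nonzero roots $4$, $\pm8/\sqrt{-a}$ and $\pm2\sqrt a$ respectively. Hensel's lemma therefore produces, in $E$, one root of $P$ of valuation $0$, two distinct roots of valuation $e$, and two distinct roots of valuation $-e$. These are all five roots.

It remains to treat $\ell=2$. Since $b$ is odd,
\begin{equation*}
P\equiv z^2(z^3+z^2+1)\pmod2.
\end{equation*}
By Hensel's lemma $P=b^2UV$ with $U,V\in\Z_2[z]$ monic, $U\equiv z^2$ and $V\equiv z^3+z^2+1$. The cubic $V$ is separable modulo $2$, so it splits over $\Q_2^{\ur}$ and $\disc(V)$ is a square there. Since $-p\equiv1\pmod4$, equation (\ref{eq:disc P}) shows that $\disc(P)$ is also a square in $\Q_2^{\ur}$. Now $\disc(P)$ and $\disc(U)\disc(V)$ differ by a nonzero square factor. Thus $\disc(U)$ is a square in $\Q_2^{\ur}$, and the quadratic $U$ splits over $\Q_2^{\ur}$ as well.
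\end{proof}

\begin{lemma}\label{lem:three}
The image of $\Frob_3$ in $\Gal(L/\Q)$ is a $4$-cycle.
\end{lemma}

\begin{proof}
As $3\nmid bp$, the reduction of $P$ modulo $3$ is a separable quintic. Its discriminant is $-1$ by (\ref{eq:disc P}) and Lemma \ref{lem:congruences}. This is not a square in $\F_3$, so $\Frob_3$ is an odd permutation. Moreover
\begin{equation*}
P\equiv(z-1)\bigl(z^4+2z^3+(2-a)z^2+z+2\bigr)\pmod3.
\end{equation*}
At $z=0,1,-1$ the quartic factor takes the values $2$, $2-a$ and $2-a$, which are nonzero in $\F_3$. So $\Frob_3$ has exactly one fixed point. An odd element of $S_5$ with exactly one fixed point is a $4$-cycle.
\end{proof}

\subsection{The prime $p$}\label{subsec:at p}

\begin{proposition}\label{prop:at p}
The algebra $\Q_p[z]/(P)$ is the product of a totally ramified cubic field and a ramified quadratic field. The groups $G_p$ and $I_p$ have the same image in $\Gal(L/\Q)$. This image is cyclic of order $6$, generated by a permutation of cycle type $(3,2)$.
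\end{proposition}

\begin{proof}
By Lemma \ref{lem:congruences} there are two embeddings $\Z[1/30,r]\rightarrow\Z_p$, exchanged by conjugation. In view of (\ref{eq:factor}) we may choose the one for which
\begin{equation*}
\varpi=\tau b^2-4a
\end{equation*}
has valuation $1$. The first identity of Lemma \ref{lem:identities} gives
\begin{equation}\label{eq:near branch point}
P=b^2(z-r)^3(z-s)^2+\varpi B
\end{equation}
in $\Z_p[z]$. The elements $b$, $r-s$, $B(r)$ and $B(s)$ are units in $\Z_p$, by Lemmas \ref{lem:norms} and \ref{lem:congruences}. Hensel's lemma thus gives a factorization $P=b^2P_3P_2$, with $P_3$ and $P_2$ monic and congruent modulo $p$ to $(z-r)^3$ and $(z-s)^2$. By (\ref{eq:near branch point}) both $P(r)$ and $P(s)$ have valuation $1$, whereas $P_2(r)$ and $P_3(s)$ are units. Therefore $P_3(z+r)$ and $P_2(z+s)$ are Eisenstein polynomials, which proves the first assertion.

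The cubic field is totally and tamely ramified, so it is generated by the cube root of a uniformizer of $\Q_p$. It is cyclic because $p\equiv1\pmod3$. The splitting field of $P$ over $\Q_p$ is its compositum with a ramified quadratic field, and so is cyclic and totally ramified of degree $6$. A generator of its Galois group has two orbits on the roots, of sizes $3$ and $2$.
\end{proof}

\section{Fields ramified at one prime}\label{sec:global}

It remains to assemble the local information and to show that there are many admissible pairs.

\subsection{Set-up: prime values of $f(m,n^2)$}\label{subsec:set-up}

We use the positive definite case of Theorem 1.1 of \cite{Xia}. For $f=x^2+y^2$ it is the theorem of \cite{FI}.

\begin{theorem}[Xiao]\label{thm:xiao}
Let $f\in\Z[x,y]$ be a primitive positive definite binary quadratic form with $f(x,1)\not\equiv x(x+1)\pmod2$. There is a constant $c_f>0$ such that, as $X\rightarrow\infty$,
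\begin{equation*}
\#\{(m,n)\in\Z^2 : f(m,n^2)\text{ is a prime}\leq X\}\sim c_f\frac{X^{3/4}}{\log X}.
\end{equation*}
\end{theorem}

Here is our main result.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $(a,b)$ be admissible and $p=Q(a,b^2)$. Then $L_{a,b}$ is an $S_5$-$p$ field, and $\Q[z]/(P_{a,b})$ is a quintic field of discriminant $-p^3$.
\item There is a constant $c>0$ such that, for all large $X$, at least $cX^{3/4}/\log X$ primes $p\leq X$ are of the form $Q(a,b^2)$ with $(a,b)$ admissible. This remains true if we also require $5$ to split completely in $L_{a,b}$.
\end{enumerate}
In particular, there is an $S_5$-$p$ field for infinitely many primes $p$.
\end{theorem}

For example, $(a,b)=(-3,1)$ is admissible, with $p=5791$ and
\begin{equation*}
P_{a,b}=z^5-5z^4+12z^3-43z^2-320z+1024.
\end{equation*}

\subsection{Proof of the main result}\label{subsec:proof}

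\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(a,b)$ be admissible. By Lemma \ref{lem:three}, the group $\Gal(L_{a,b}/\Q)$ has an orbit of size at least $4$ on the roots of $P_{a,b}$. By Proposition \ref{prop:at p} it fixes no root. It is therefore transitive. It contains a transposition, namely the cube of an element of cycle type $(3,2)$, and a transitive group of prime degree containing a transposition is the full symmetric group. Together with Proposition \ref{prop:unramified}, this shows that $L_{a,b}$ is an $S_5$-$p$ field.

It follows that $K=\Q[z]/(P_{a,b})$ is a field whose discriminant is, up to sign, a power of $p$. Since $p$ is tamely ramified, Proposition \ref{prop:at p} shows that the exponent is $(3-1)+(2-1)=3$. The sign is that of $\disc(P_{a,b})$, which is negative by (\ref{eq:disc P}). This proves the first part.

For the second part we apply Theorem \ref{thm:xiao} to
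\begin{equation*}
f(x,y)=Q(15x+6y,25y)=14400x^2+19020xy+3302179y^2.
\end{equation*}
This form is positive definite by (\ref{eq:square}). It is primitive because $14400=2^63^25^2$ and $3302179$ is prime to $30$. Also $f(x,1)\equiv1\pmod2$, so all the hypotheses hold.

Suppose that $p=f(m,n^2)$ is prime. The first two coefficients of $f$ are divisible by $225$ and by $15$ respectively. Hence $9\mid p$ if $3\mid n$, and $25\mid p$ if $5\mid n$. So $n$ is prime to $15$, and
\begin{equation*}
(a,b)=(15m+6n^2,\,5n)
\end{equation*}
is an admissible pair with $Q(a,b^2)=p$. We have $5\mid b$ and $a\equiv n^2\not\equiv0\pmod5$. Since $-1$ is a square modulo $5$, both $a$ and $-a$ are squares in $\Q_5$. By Proposition \ref{prop:unramified}, the prime $5$ splits completely in $L_{a,b}$.

Finally we bound the number of pairs $(m,n)$ that give the same prime $p$. By (\ref{eq:square}), the algebraic integer
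\begin{equation*}
32a+5b^2+75b^2\sqrt{-15}
\end{equation*}
has norm $16p$, and it determines $m$ and $n^2$. The ring of integers of $\Q(\sqrt{-15})$ has two units and at most $10$ ideals of norm $16p$. So each $p$ arises from at most $40$ pairs, and any positive $c<c_f/40$ will do.
\end{proof}

\subsection{Applications}\label{subsec:applications}

Fix an admissible pair $(a,b)$, and write $p=Q(a,b^2)$ and $L=L_{a,b}$. An isomorphism $S_5\cong\PGL_2(\F_5)$ turns $L$ into a surjection $\tilde\rho:G_\Q\rightarrow\PGL_2(\F_5)$. We first lift it, by the argument of Tate explained in Section 6 of \cite{Ser77}.

\begin{proposition}\label{prop:lift}
There is a lift $\rho:G_\Q\rightarrow\GL_2(\Fbar_5)$ of $\tilde\rho$ that is unramified at all primes other than $p$ and satisfies $\rho|_{I_p}\cong\psi\oplus1$ for a character $\psi$ of $I_p$ of order $6$. This representation is odd and irreducible, and has conductor $p$. The kernel of $\det\rho$ fixes the subfield of $\Q(\zeta_p)$ of degree $6$ and no larger field.
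\end{proposition}

\begin{proof}
Tate's theorem states that $H^2(G_\Q,\Q/\Z)=0$ for the trivial action. The group $\Fbar_5^\times$ is isomorphic to a direct summand of $\Q/\Z$, so $\tilde\rho$ has some lift $\rho_0$.

Next we choose local lifts $\rho_\ell$ of $\tilde\rho|_{G_\ell}$. For $\ell\neq p$ we take an unramified lift, obtained by lifting the image of $\Frob_\ell$. By Proposition \ref{prop:at p}, the group $\tilde\rho(G_p)=\tilde\rho(I_p)$ is cyclic of order $6$. As $6$ is prime to $5$, this group is conjugate in $\PGL_2(\Fbar_5)$ to a group of diagonal matrices. We may thus take $\rho_p\cong\psi\oplus1$, where $\psi$ is a character of $G_p$ whose restriction to $I_p$ has order $6$.

For every $\ell$ we have $\rho_\ell=\rho_0|_{G_\ell}\otimes\eta_\ell$ for a character $\eta_\ell$ of $G_\ell$, and almost all the $\eta_\ell$ are unramified. By class field theory $G_\Q^{\ab}$ is the product of the inertia subgroups of the groups $G_\ell^{\ab}$. Hence there is a character $\eta$ of $G_\Q$ that agrees with $\eta_\ell$ on $I_\ell$ for all $\ell$. The lift $\rho=\rho_0\otimes\eta$ has the required restrictions to inertia. It is tamely ramified at $p$ with a line of inertia invariants, so its conductor is $p$.

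The image of $\rho$ is not solvable, so $\rho$ is irreducible. The field $L$ contains $\sqrt{-p}$ by (\ref{eq:disc P}). Complex conjugation is therefore sent to a non-scalar involution, which has determinant $-1$. Lastly, $\det\rho$ is tame at $p$ and unramified at the other primes, so it factors through $\Gal(\Q(\zeta_p)/\Q)$. This group is a quotient of $I_p$, on which $\det\rho=\psi$ has order $6$.
\end{proof}

\begin{theorem}\label{thm:cyclotomic}
For $\gg X^{3/4}/\log X$ primes $p\leq X$, the field $\Q(\zeta_p)$ has an everywhere unramified Galois extension with group $\SL_2(\F_5)$. The same holds for its subfield of degree $6$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} it suffices to treat $p=Q(a,b^2)$ with $(a,b)$ admissible. Let $k$ be either $\Q(\zeta_p)$ or its subfield of degree $6$, and restrict the representation of Proposition \ref{prop:lift} to the absolute Galois group $G_k$. The determinant is trivial on $G_k$. Since $\rho|_{I_p}\cong\det\rho|_{I_p}\oplus1$, the restriction is unramified at the unique place above $p$, and hence at every finite place. The infinite places of $k$ are complex because $\sqrt{-p}\in k$.

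The largest abelian subextension of $L/\Q$ is $\Q(\sqrt{-p})$. Thus $L\cap k=\Q(\sqrt{-p})$ and $\tilde\rho(G_k)=\PSL_2(\F_5)$. The preimage of this group in $\SL_2(\Fbar_5)$ is $\SL_2(\F_5)$, so $\rho(G_k)$ is a subgroup of $\SL_2(\F_5)$ of index at most $2$. The index is $1$ because $\SL_2(\F_5)$ is perfect.
\end{proof}

Our second application concerns Katz modular forms of weight one. Eigenforms of this kind that do not lift to characteristic $0$ have been found by computer in many levels (see \cite{Buz} and \cite{Sch}). We need the following case of Serre's conjecture. Let $\ell$ be an odd prime and let $\sigma:G_\Q\rightarrow\GL_2(\Fbar_\ell)$ be odd, irreducible and unramified at $\ell$, of conductor $N$. Then $\sigma$ is attached to a Katz cuspidal eigenform of weight one on $\Gamma_1(N)$ over $\Fbar_\ell$. This is the theorem of Khare and Wintenberger \cite{KW}, combined with Theorem 4.5 of \cite{Edi} and, for the exceptional case left open there, with \cite{CV}.

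\begin{theorem}\label{thm:weight one}
For $\gg X^{3/4}/\log X$ primes $p\leq X$ there is a Katz cuspidal eigenform $g$ of weight one on $\Gamma_1(p)$ over $\Fbar_5$ with the following properties:
\begin{enumerate}
\item its Galois representation has projective image $\PGL_2(\F_5)$, is unramified at $5$, and sends $\Frob_5$ to a scalar,
\item no eigenform of weight one in characteristic $0$, of any level, has Hecke eigenvalues reducing to those of $g$ at all but finitely many primes.
\end{enumerate}
\end{theorem}

\begin{proof}
Take an admissible pair for which $5$ splits completely in $L$. Theorem \ref{thm:main} provides the stated number of primes $p$. The result just quoted attaches a form $g$ to the representation $\rho$ of Proposition \ref{prop:lift}. The first property holds because $\tilde\rho(G_5)$ is trivial.

Suppose that an eigenform as in the second property existed. By Deligne and Serre \cite{DS} it has a two-dimensional Galois representation with finite image, and by the Chebotarev and Brauer-Nesbitt theorems the irreducible representation $\rho$ is a reduction of it. Then $S_5$ would be a quotient of a finite subgroup of $\PGL_2(\C)$. This is impossible, since every such subgroup is solvable or isomorphic to $A_5$.
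\end{proof}

\begin{remark}
The fields $L_{a,b}$ are not totally real, so they do not address the form of the Boston-Markin conjecture in which the infinite place is counted among the ramified primes. We also do not know whether some non-abelian \emph{simple} group $G$ admits a $G$-$p$ field for infinitely many $p$.
\end{remark}

\begin{thebibliography}{Ser77}

\bibitem[BEF]{BEF} L. Bary-Soroker, A. Entin and A. Fehm, \emph{The minimal ramification problem for rational function fields over finite fields}, arXiv:2106.09126.

\bibitem[BSS]{BSS} L. Bary-Soroker and T. M. Schlank, \emph{Sieves and the minimal ramification problem}, J. Inst. Math. Jussieu \textbf{19} (2020), 919--945.

\bibitem[Bec]{Bec} S. Beckmann, \emph{On extensions of number fields obtained by specializing branched coverings}, J. Reine Angew. Math. \textbf{419} (1991), 27--53.

\bibitem[BM]{BM} N. Boston and N. Markin, \emph{The fewest primes ramified in a $G$-extension of $\Q$}, Ann. Sci. Math. Qu\'ebec \textbf{33} (2009), 145--154.

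\bibitem[Buz]{Buz} K. Buzzard, \emph{Computing weight one modular forms over $\C$ and $\Fbar_p$}, Computations with modular forms, Springer, 2014, pp.~129--146.

\bibitem[CV]{CV} R. F. Coleman and J. F. Voloch, \emph{Companion forms and Kodaira-Spencer theory}, Invent. Math. \textbf{110} (1992), 263--281.

\bibitem[DG]{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem[DS]{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 507--530.

\bibitem[Dem]{Dem} L. Demb\'el\'e, \emph{A non-solvable Galois extension of $\Q$ ramified at $2$ only}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 111--116.

\bibitem[DGV]{DGV} L. Demb\'el\'e, M. Greenberg and J. Voight, \emph{Nonsolvable number fields ramified only at $3$ and $5$}, Compos. Math. \textbf{147} (2011), 716--734.

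\bibitem[Die]{Die} L. V. Dieulefait, \emph{A non-solvable extension of $\Q$ unramified outside $7$}, Compos. Math. \textbf{148} (2012), 669--674.

\bibitem[Edi]{Edi} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992), 563--594.

\bibitem[Elk]{Elk} N. D. Elkies, \emph{Shimura curve computations}, Algorithmic number theory (ANTS-III), Lecture Notes in Comput. Sci., vol. 1423, Springer, 1998, pp.~1--47.

\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. (2) \textbf{148} (1998), 945--1040.

\bibitem[JR]{JR} J. W. Jones and D. P. Roberts, \emph{Number fields ramified at one prime}, Algorithmic number theory (ANTS-VIII), Lecture Notes in Comput. Sci., vol. 5011, Springer, 2008, pp.~226--239.

\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I), (II)}, Invent. Math. \textbf{178} (2009), 485--504 and 505--586.

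\bibitem[Pla]{Pla} B. Plans, \emph{On the minimal number of ramified primes in some solvable extensions of $\Q$}, Pacific J. Math. \textbf{215} (2004), 381--391.

\bibitem[Sch]{Sch} G. J. Schaeffer, \emph{Hecke stability and weight $1$ modular forms}, Math. Z. \textbf{281} (2015), 159--191.

\bibitem[Ser73]{Ser73} J.-P. Serre, \emph{Congruences et formes modulaires (d'apr\`es H. P. F. Swinnerton-Dyer)}, S\'eminaire Bourbaki, Exp. 416, Lecture Notes in Math., vol. 317, Springer, 1973, pp.~319--338.

\bibitem[Ser77]{Ser77} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic number fields (Durham, 1975), Academic Press, 1977, pp.~193--268.

\bibitem[Shu]{Shu} M. Shusterman, \emph{The tamely ramified geometric quantitative minimal ramification problem}, arXiv:2211.16983.

\bibitem[Xia]{Xia} S. Y. Xiao, \emph{Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic}, Algebra Number Theory \textbf{18} (2024), 1619--1679; arXiv:2111.04136.

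\end{thebibliography}

\end{document}
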